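# SELF-SIMILAR BLOW-UP FOR ENERGY-SUPERCRITICAL NONLINEAR SCHRÖDINGER EQUATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the focusing Schrödinger equation has infinitely many smooth, radial, self-similar blow-up profiles for every energy-supercritical power in dimensions $3\le n\le 10$, and for every such power below the Joseph–Lundgren exponent when $n\geq 11$. Each profile describes the singularity of a classical solution with finite mass, energy and variance. The profiles can be viewed as outgoing states of a repulsive harmonic oscillator, for which the nonlinearity is short range. They persist under a small dissipation. No computer assistance is used.

## 1. INTRODUCTION

We are concerned with the focusing Schrödinger equation

$$i\partial_t u+\frac12\Delta u=-|u|^{2\sigma}u,\quad (t,x)\in\mathbb R\times\mathbb R^n,\tag{1.1}$$

with $\sigma>0$. Set $a=1/\sigma$ and $s=n/2-a$. The scaling of (1.1) preserves the norms of $\dot H^s$ and $L^{n\sigma}$, and the equation is energy-supercritical when $s>1$. We write $\Sigma=\{f\in H^1\,;\ |x|f\in L^2\}$.

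For $s\ge0$, the virial identity shows that smooth solutions in $\Sigma$ with negative energy blow up [Gla77], but it does not describe the singularity. The scenario proposed by Zakharov ([Zak72], see also [SS99]) is self-similar collapse,

$$U(t,x)=\frac{1}{L^{a+i\beta}}\,Q\Big(\frac xL\Big),\qquad L=\sqrt{-2t},\quad t<0,\tag{1.2}$$

with $\beta\in\mathbb R$. This function solves (1.1) if and only if

$$\frac12\Delta Q+i\,(aQ+y\cdot\nabla Q)-\beta Q+|Q|^{2\sigma}Q=0.\tag{1.3}$$

A general radial solution of (1.3) has a rapidly oscillating tail, and then $U$ has no smooth limit anywhere as $t\uparrow0$. We call a **profile** a smooth, radial, nowhere vanishing solution of (1.3) such that, for some $c>0$ and every $\alpha\in\mathbb N^n$,

$$Q(y)=c\,|y|^{-a-i\beta}\big(1+O(|y|^{-2})\big)\ \text{ as }|y|\to\infty,\qquad |\partial^\alpha Q(y)|\le C_\alpha\langle y\rangle^{-a-|\alpha|}.\tag{1.4}$$

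The existence results in the literature concern $s<1$. For $0<s\ll1$, profiles were constructed in [KL95] and [BMR21], and blow-up at the self-similar rate in [MRS10]. The cubic equation in $\mathbb R^3$ was treated with computer assistance in [DS24] and [DF24]; the latter work also covers $n=1$, $\sigma=2.3$.

For $s>1$, singularities of other kinds have been described: blow-up on a sphere for the quintic equation [RS09], concentration of a stationary solution when $n\ge11$ and $\sigma$ is above the Joseph–Lundgren exponent [MRR15], and a continuum of blow-up rates [Li26]. For the *defocusing* equation, blow-up was discovered in [MRRS22], and self-similar examples were obtained recently in [BCGS26] and [Ope26]. For the focusing energy-supercritical heat and wave equations, infinitely many self-similar solutions are known below the Joseph–Lundgren exponent ([Tro87], [Lep88], [BQ89], [CRS19], [DD20]). We prove the corresponding statement for (1.1).

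The problem is related to the study by Carles [Car03] of the repulsive harmonic potential. If $u$ solves (1.1), and $v(\tau,y)=L^{n/2}e^{i|y|^2/2}u(t,Ly)$ with $L=e^{-\tau}$, then

$$i\partial_\tau v+\frac12\Delta v=-\frac{|y|^2}{2}v-e^{(n\sigma-2)\tau}|v|^{2\sigma}v.\tag{1.5}$$

The blow-up time is sent to infinity, and (1.2) becomes the decaying state $e^{(i\beta-s)\tau}e^{i|y|^2/2}Q(y)$. Z. Li [Li23] used this link to study the stability of given profiles when $0<s<1$. Three examples illustrate our construction.

*Example* 1. The rays of (1.5) escape like $e^\tau$. It is shown in [Car03] that such spreading makes every power short range, so that the equation can be solved from infinity. Here the nonlinear potential is $|Q|^{2\sigma}=O(|y|^{-2})$, which is integrable along rays. The sum of the two Heisenberg observables of [Car03] is
$$e^\tau(y+i\nabla)=ie^\tau e^{i|y|^2/2}\,\nabla\big(e^{-i|y|^2/2}\,\cdot\,\big),$$
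and (1.4) says that each application of this operator gains a power of $|y|$: the state is purely outgoing. A fixed point argument will produce such states outside a ball, with $(c,\beta)$ as parameters.

*Example* 2. If $s>1$, then $Q_*=c_*|y|^{-a}$, with $c_*^{2\sigma}=a(n-2-a)/2$, solves (1.3) for $\beta=0$. It is outgoing, but singular at the origin.

*Example* 3. If $Q(0)$ is large, then near the origin $Q$ is close to a solution of $\frac12\Delta W+W^{2\sigma+1}=0$. This solution oscillates around $Q_*$, like $\cos(\nu\log|y|)$ up to a phase, when [JL73]

$$1<s<2+\sqrt{n-1},\qquad\text{with }\ \nu:=\sqrt{n-1-(s-2)^2}.\tag{1.6}$$

As $Q(0)$ grows, the regular solutions spiral towards $Q_*$, and should meet the outgoing states once every half turn.

The matching in the last example is the scheme of [CRS19] and [DD20]. For (1.3), the linearization at $Q_*$ is a coupled system, and two real conditions must be met at infinity. The main point is to prove transversality for every power. We do so by solving the linearized system explicitly.

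**Theorem 1.1.** *Let $n\ge3$ and $\sigma>2/(n-2)$, with $\sigma<2/(n-4-2\sqrt{n-1})$ if $n\ge11$; that is, assume (1.6).*

*1. For every sufficiently large integer $j$, there exist $\beta_j\in\mathbb R$ and a profile $Q_j$ solving (1.3) with $\beta=\beta_j$.*

*2. There exist $A>0$ and $B\neq0$ such that, as $j\to\infty$,*
$$|Q_j(0)|\sim Ae^{j\pi/(\sigma\nu)},\qquad \beta_j\sim(-1)^jB\,e^{-j\pi(s-1)/\nu}.$$

*3. Let $W_j$ be the radial solution of $\frac12\Delta W+W^{2\sigma+1}=0$ with $W_j(0)=|Q_j(0)|$. Then $|Q_j|/W_j\to1$ uniformly on $\mathbb R^n$.*

The solutions (1.2) have infinite mass and energy. They can be localized without changing the singularity.

**Theorem 1.2.** *Let $s>1$, let $Q$ be a profile, and let $\ell>n/2+2$ be an integer. There exist $T>0$, a radial solution $u\in C([-T,0[\,;H^\ell\cap\Sigma)$ of (1.1), and $u^*\in\Sigma$, equal to $c|x|^{-a-i\beta}$ for $|x|\le2$, such that as $t\uparrow0$:*

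- *$\|u(t)-U(t)\|_{H^\ell(|x|<1)}=O(|t|^\ell)$.*
- *$u(t)\to u^*$ in $\Sigma$, and in $H^\ell(|x|>r)$ for every $r>0$.*
- *$|u(t,x)|\le C|x|^{-1/\sigma}$, while*
$$\|u(t)\|_{L^\infty}\sim\frac{\|Q\|_{L^\infty}}{(2|t|)^{1/(2\sigma)}},\qquad \|u(t)\|_{L^{n\sigma}}^{n\sigma}\sim\frac{c^{n\sigma}|\mathbb S^{n-1}|}{2}\log\frac1{|t|}.$$

Thus, under (1.6), type I blow-up occurs at a single point, in infinitely many ways, and the critical norm in weak $L^{n\sigma}$ stays bounded. This covers all supercritical powers in $\mathbb R^3$, the quintic equation for $4\le n\le11$, and the cubic equation for $5\le n\le12$.

Plecháč and Šverák [PS01] studied the dissipative equation

$$i\partial_tu+\frac{1-i\mu}{2}\Delta u=-|u|^{2\sigma}u,\qquad \mu>0,\tag{1.7}$$

as a model for the Navier–Stokes equations. Branches of profiles are obtained in [DF24] for two energy-subcritical pairs $(n,\sigma)$. Our argument yields the following.

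**Corollary 1.3.** *Assume (1.6), and let $J\ge1$. If $\mu>0$ is sufficiently small, then (1.7) has at least $J$ solutions of the form (1.2), with $Q$ smooth, radial, satisfying (1.4), and with distinct values of $|Q(0)|$.*

*Remark.* We do not settle the existence of profiles when $n\geq11$ and $s\ge2+\sqrt{n-1}$, where the oscillations of Example 3 disappear. We make no claim about stability.

Outgoing states are constructed in Section 2. The linearization at $Q_*$ is solved in Section 3, and the regular solutions are analyzed in Section 4. Section 5 contains the proofs of Theorem 1.1 and Corollary 1.3, and Section 6 that of Theorem 1.2.

## 2. SOLVING THE PROFILE EQUATION FROM INFINITY

We assume (1.6) until the end of Section 5. Set $r=|y|$, $D=r\partial_r$, and

$$m=s-1>0,\qquad \Lambda=a(a+2m)=2c_*^{2\sigma},\qquad K=2\sigma\Lambda=n-2+2m.$$

The polynomial $P(\gamma)=\gamma^2+2m\gamma+K$ has the non-real roots $\gamma_\pm=-m\pm i\nu$.

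For radial $Q$, the function $f=Q/Q_*$ turns (1.3) into

$$D^2f+2mDf+2ir^2Df-2\beta r^2f+\Lambda\big(|f|^{2\sigma}-1\big)f=0.\tag{2.1}$$

Where $f\ne0$, set $\rho=|f|$ and $\phi=\operatorname{Im}(Df/f)$. Then (2.1) reads

$$\begin{cases}D^2\rho+2mD\rho+\Lambda(\rho^{2\sigma}-1)\rho=(\phi^2+2r^2\phi+2\beta r^2)\rho,\\ D\big(r^{2m}\rho^2\phi\big)=-2r^{2m+2}\rho\,D\rho.\end{cases}\tag{2.2}$$

This is a first order system for $Z=(\rho-1,D\rho,\phi)\in\mathbb R^3$, smooth near $Z=0$. The value $Z(1)$ determines $f$ up to a constant phase. Linearizing in $(Z,\beta)$ at $(0,0)$, with variations $(h,Dh,\varphi)$ and $b$, we find

$$P(D)h=2r^2(\varphi+b),\qquad (D+2m)\varphi=-2r^2Dh.\tag{2.3}$$

**Definition 2.1.** A smooth function $h(r)$ is **slow** if $\frac{d^k}{dz^k}h(\sqrt z)=O(z^{-k})$ as $z\to+\infty$, for every $k\ge0$.

Families of solutions at infinity are also used in [PS01], [BMR21] and [DF24]. For large $s$, the oscillating mode is visible only after many differentiations. We exclude it by working with holomorphic functions.

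**Proposition 2.2** (Outgoing states). *For $(c,\beta)\in\mathbb R^2$ close to $(1,0)$, there is a nowhere vanishing solution $f$ of (2.1) on $[1,\infty[$ with the following properties.*

*1. For large $r$, $f(r)=r^{-i\beta}g(r^2)$, where $g$ is holomorphic in a half-plane $\{\operatorname{Re}z>z_0\}$, and $g(z)=c+O(1/|z|)$. Moreover, $|f|\to1$ uniformly on $[1,\infty[$ as $(c,\beta)\to(1,0)$.*

*2. The map $Z^{\rm out}(c,\beta):=Z(1)$ is $C^1$ and vanishes at $(1,0)$. Let $\mathcal O$ be its differential there. Then $\mathcal O(d,b)$ is the value at $r=1$ of a solution $(h,Dh,\varphi)$ of (2.3) such that $h$ is slow and $h(r)\to d$ as $r\to\infty$.*

*Proof.* With $z=r^2$ and $f=z^{-i\beta/2}g(z)$, Eq. (2.1) becomes

$$g''+\Big(i+\frac{s-i\beta}{z}\Big)g'=\frac{\mathcal N_\beta(g)}{z^2},\qquad \mathcal N_\beta(g)=\frac14\big(\beta^2+2im\beta+\Lambda-\Lambda|g|^{2\sigma}\big)g.\tag{2.4}$$

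Let $z_0\ge1$, and let $\mathcal H$ be the real Banach space of bounded holomorphic functions on $\{\operatorname{Re}z>z_0\}$. Set $g^\sharp(z)=\overline{g(\bar z)}$. For $\|g-1\|_{\mathcal H}<1$, we interpret $|g|^{2\sigma}$ as $g^\sigma(g^\sharp)^\sigma$, which is consistent on the real axis. Then $\mathcal N_\beta$ is smooth with values in $\mathcal H$. It is bounded and Lipschitz on the ball $\|g-1\|_{\mathcal H}\le1/2$, uniformly in $|\beta|\le1$ and $z_0$.

For $N\in\mathcal H$, define

$$\mathcal K_\beta N(z)=-\frac{i}{z^2}\int_0^\infty\Big(\frac{z+i\tau}{z}\Big)^{s-2-i\beta}e^{-\tau}N(z+i\tau)\,d\tau.\tag{2.5}$$

This equals $-z^{-s+i\beta}e^{-iz}\int_z^{z+i\infty}\xi^{s-2-i\beta}e^{i\xi}N(\xi)\,d\xi$, so it solves
$$k'+\Big(i+\frac{s-i\beta}z\Big)k=\frac{N}{z^2}.$$
The quotient $(z+i\tau)/z$ has argument in $]-\pi,\pi[$ and modulus between $(1+\tau)^{-1}$ and $1+\tau$. Therefore $|\mathcal K_\beta N(z)|\le C|z|^{-2}\|N\|_{\mathcal H}$, with $C$ independent of $z_0$. The derivatives in $\beta$ only add logarithmic factors in (2.5), and satisfy the same bound.

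We solve
$$g(z)=c-\int_0^\infty\mathcal K_\beta\mathcal N_\beta(g)(z+\tau)\,d\tau .$$
Since $|z+\tau|^2\ge|z|^2+\tau^2$, the integral is bounded by $C|z|^{-1}\|\mathcal N_\beta(g)\|_{\mathcal H}$. For $z_0$ large, $|c-1|\le1/4$ and $|\beta|\le1$, the right hand side is thus a contraction of the above ball into its interior. Its fixed point solves (2.4), is $c+O(1/|z|)$, and is a $C^1$ function of $(c,\beta)$. It equals $1$ at $(1,0)$, because $\mathcal N_0(1)=0$.

For $(c,\beta)$ close to $(1,0)$, the solution extends down to $r=1$ and stays close to $1$ in modulus, by smooth dependence for ordinary differential equations.

Let $\dot g\in\mathcal H$ be the derivative of $g$ at $(1,0)$ in the direction $(d,b)$. Differentiating the fixed point equation gives $\dot g=d+O(1/|z|)$. The corresponding variation of $Z$ solves (2.3), with $h(\sqrt z)=\frac12(\dot g+\dot g^\sharp)(z)$ for large $z$. By Cauchy's estimates, $h$ is slow. □

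## 3. THE LINEARIZED PROBLEM

For $\gamma\in\{\gamma_+,\gamma_-,2\}$, define

$$h_\gamma=\sum_{k\ge0}\kappa_kr^{\gamma+4k},\qquad \varphi_\gamma=-2\sum_{k\ge0}\frac{\gamma+4k}{\gamma+4k+2m+2}\,\kappa_kr^{\gamma+4k+2},$$

where $\kappa_0=1$ and

$$\kappa_{k+1}=-\frac{4(\gamma+4k)}{(\gamma+4k+2m+2)\,P(\gamma+4k+4)}\,\kappa_k.\tag{3.1}$$

No denominator vanishes, and the series converge for all $r>0$. Term by term,
$$(D+2m)\varphi_\gamma=-2r^2Dh_\gamma,\qquad P(D)h_\gamma-2r^2\varphi_\gamma=P(\gamma)r^\gamma .$$
Hence, for $\zeta\in\mathbb C$ and $b\in\mathbb R$,

$$(h,\varphi)=\operatorname{Re}\big(\zeta\,(h_{\gamma_+},\varphi_{\gamma_+})\big)+\frac{2b}{P(2)}(h_2,\varphi_2)\tag{3.2}$$

solves (2.3). Let $\mathcal I(\zeta,b)\in\mathbb R^3$ be the value of $(h,Dh,\varphi)$ at $r=1$.

**Lemma 3.1.** *The pair (3.2) is the only solution of (2.3) such that, as $r\to0$,*
$$\big|h-\operatorname{Re}(\zeta r^{\gamma_+})\big|+\big|Dh-\operatorname{Re}(\zeta\gamma_+r^{\gamma_+})\big|+|\varphi|=O(r^{1-m}).$$

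*Proof.* The series show that (3.2) satisfies this estimate. The difference $X$ of two such solutions is $O(r^{1-m})$ and solves $DX=(A_0+O(r^2))X$. The constant matrix $A_0$ has the distinct eigenvalues $\gamma_+$, $\gamma_-$ and $-2m$. By Gronwall's lemma, $|X(r)|\le C(r'/r)^m|X(r')|$ for $0<r'\le r\le1$. Letting $r'\to0$ gives $X=0$. □

We use one classical result on generalized hypergeometric functions ([DLMF], §16.11, formula 16.11.8). Let $p_1,p_2,q_1,q_2,q_3\in\mathbb C\setminus\{0,-1,-2,\dots\}$, with $p_1-p_2\notin\mathbb Z$, and set $\vartheta=\frac12+p_1+p_2-q_1-q_2-q_3$. As $z\to+\infty$,

$$\begin{aligned}&{}_2F_3\Big(p_1,p_2;q_1,q_2,q_3;-\frac{z^2}4\Big)\\&\qquad=\frac{\Gamma(q_1)\Gamma(q_2)\Gamma(q_3)}{\sqrt\pi\,\Gamma(p_1)\Gamma(p_2)}\Big(\frac z2\Big)^{\vartheta}\Big(\cos\Big(z+\frac{\pi\vartheta}2\Big)+O\Big(\frac1z\Big)\Big)+\Pi(z),\end{aligned}\tag{3.3}$$

where $\Pi$ is a finite linear combination of the powers $z^{-2p_1-2k}$ and $z^{-2p_2-2k}$, $k\in\mathbb N$.

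**Lemma 3.2.** *Suppose that $\sum_\gamma d_\gamma h_\gamma$ is slow, where $\gamma$ runs over $\{\gamma_+,\gamma_-,2\}$ and $d_\gamma\in\mathbb C$. If one of the three coefficients vanishes, then they all vanish.*

*Proof.* By (3.1), with $z=r^2$,
$$h_\gamma=z^{\gamma/2}\,{}_2F_3\Big(\frac\gamma4,\,1;\ \frac{\gamma+2m+2}4,\ 1+\frac{\gamma-\gamma_+}4,\ 1+\frac{\gamma-\gamma_-}4;\ -\frac{z^2}4\Big).$$
Each parameter is either positive or non-real, and $\gamma/4\notin\mathbb Z$. So (3.3) applies, with $\vartheta=-s-\gamma/2$:
$$h_\gamma=C_\gamma z^{-s}\cos\Big(z-\frac{\pi s}2-\frac{\pi\gamma}4\Big)+\Pi_\gamma(z)+O(z^{-s-1}).$$
Here $C_\gamma\ne0$, and $\Pi_\gamma$ is a finite combination of powers of $z$ whose exponents have non-positive real part.

Let $k>s$ be an integer, and apply $k$ times the difference operator $H(z)\mapsto H(z+\pi)-H(z)$. Slow functions, including $\Pi_\gamma$, become $O(z^{-k})$. The oscillating term is multiplied by $(-2)^k$, up to $O(z^{-s-1})$. It follows that
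$$\sum_\gamma d_\gamma C_\gamma\cos\Big(z-\frac{\pi s}2-\frac{\pi\gamma}4\Big)$$
tends to zero at infinity. Being periodic, it vanishes identically.

The Wronskian of two of these cosines is $\pm\sin(\pi(\gamma-\gamma')/4)$. It is not zero, because $\gamma-\gamma'$ is non-real for each of the three pairs. Any two of the cosines are therefore linearly independent, and the lemma follows. □

**Proposition 3.3** (Transversality). *The kernel of the $\mathbb R$-linear map*
$$\mathcal M:\mathbb C\times\mathbb R^2\to\mathbb R^3,\qquad \mathcal M(\zeta,d,b)=\mathcal I(\zeta,b)-\mathcal O(d,b),$$
*is a line. Its non-zero elements satisfy $\zeta\ne0$ and $b\ne0$.*

*Proof.* Let $(\zeta,d,b)$ be in the kernel. The solution (3.2) then coincides on $[1,\infty[$ with that of Proposition 2.2. Hence
$$h=\frac\zeta2h_{\gamma_+}+\frac{\bar\zeta}2h_{\gamma_-}+\frac{2b}{P(2)}h_2$$
is slow and tends to $d$. If $\zeta=0$ or $b=0$, Lemma 3.2 gives $\zeta=b=0$, and then $d=0$. In particular, the linear form $b$ is injective on the kernel, whose dimension is thus at most one. It is at least one, since $\mathcal M$ maps a four-dimensional space to $\mathbb R^3$. □

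## 4. SOLVING THE PROFILE EQUATION FROM THE ORIGIN

Let $W$ be the radial solution of $\frac12\Delta W+|W|^{2\sigma}W=0$ with $W(0)=c_*$, and set $F=W/Q_*$. Then $F\sim r^a$ and $DF\sim ar^a$ as $r\to0$, and

$$D^2F+2mDF+\Lambda(|F|^{2\sigma}-1)F=0.$$

We introduce the weight $w(r)=\min(r^a,r^{-m})$ and the operator
$$\mathcal L=D^2+2mD+\Lambda\big((2\sigma+1)|F|^{2\sigma}-1\big).$$
The first point below goes back to [JL73]; we include its proof.

**Lemma 4.1.** *1. The function $F$ is defined on $]0,\infty[$, is comparable to $\min(r^a,1)$, and satisfies $|DF|\le Cw$. There exists $\zeta_0\ne0$ such that, as $r\to\infty$,*
$$F=1+\operatorname{Re}(\zeta_0r^{\gamma_+})+O(r^{-2m}),\qquad DF=\operatorname{Re}(\zeta_0\gamma_+r^{\gamma_+})+O(r^{-2m}).$$
*2. If $\mathcal L\eta=0$ and $0<r'\le r$, then*
$$(|\eta|+|D\eta|)(r)\le C\,\frac{w(r)}{w(r')}\,(|\eta|+|D\eta|)(r').$$

*Proof.* The quantity
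$$E=\frac12(DF)^2+\Lambda\Big(\frac{|F|^{2\sigma+2}}{2\sigma+2}-\frac{F^2}2\Big)$$
tends to zero as $r\to0$, and $DE=-2m(DF)^2$. So $E<0$, and $F$ is global and positive. For $r\ge1$, the orbit $(F,DF)$ stays in a compact subset of $\{F>0\}$. By LaSalle's principle, it converges to $(1,0)$.

The function $\xi=DF-\gamma_-(F-1)$ never vanishes, since $F$ is not constant, and $D\xi=\gamma_+\xi+O(|\xi|^2)$. Thus $\xi$ decays like a power of $r$, and $D\log(r^{-\gamma_+}\xi)=O(|\xi|)$ is integrable for $dr/r$. This gives $\xi=\xi_0r^{\gamma_+}(1+O(r^{-m}))$ with $\xi_0\neq0$. Real and imaginary parts yield the first point.

The potential in $\mathcal L$ is $-\Lambda+O(r^2)$ at zero, and $K+O(r^{-m})$ at infinity. Both errors are integrable for $dr/r$. The limiting operators have the simple characteristic roots $\{a,-a-2m\}$ and $\{\gamma_+,\gamma_-\}$, respectively. Gronwall's lemma on $]0,1]$ and on $[1,\infty[$ gives the second point. □

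For $\lambda>0$, let $Q$ be the radial solution of (1.3) with $Q(0)=c_*\lambda^{-a}$. It is obtained from the Volterra equation

$$Q'(r)=-2r^{1-n}e^{-ir^2}\int_0^r\tau^{n-1}e^{i\tau^2}\big(ia-\beta+|Q(\tau)|^{2\sigma}\big)Q(\tau)\,d\tau,\tag{4.1}$$

and depends continuously on $(\lambda,\beta)$. We define $\rho$, $\phi$ and $Z$ as in Section 2. Write $F_\lambda=F(\cdot/\lambda)$ and $w_\lambda=w(\cdot/\lambda)$, and let $\mathcal L_\lambda$ be the operator $\mathcal L$ with $F_\lambda$ in place of $F$. Lemma 4.1 shows that for $0<\lambda\le1$ and $0<r\le1$,

$$\lambda^mF_\lambda\le Cw_\lambda,\qquad \theta_\lambda:=\sup_{0<r\le1}\frac{rw_\lambda}{F_\lambda}\le C(\lambda+\lambda^m).\tag{4.2}$$

**Proposition 4.2** (Regular solutions). *Let $M>0$. If $\lambda$ is sufficiently small and $|\beta|\le M\lambda^m$, then $Q$ is defined and does not vanish on $[0,1]$. On $]0,1]$,*

$$|\rho-F_\lambda|+|D(\rho-F_\lambda)|\le C_M\,rw_\lambda,\qquad |\phi|\le C_M\,\frac{r^2w_\lambda}{F_\lambda}.\tag{4.3}$$

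*Moreover, $Z^{\rm in}(\lambda,\beta):=Z(1)$ satisfies, uniformly for $|b|\le M$,*

$$\lambda^{-m}Z^{\rm in}(\lambda,b\lambda^m)-\mathcal I(\zeta_0\lambda^{-i\nu},b)\underset{\lambda\to0}{\longrightarrow}0.\tag{4.4}$$

*Proof.* **Step 1. A priori estimates.** Set $\eta=\rho-F_\lambda$ and
$$Y(r)=\sup_{]0,r]}\frac{|\eta|+|D\eta|}{w_\lambda}.$$
For fixed $(\lambda,\beta)$, (4.1) gives $Y(r)=O(r^2)$ as $r\to0$. Let $B_0$ be a constant, to be fixed below. Suppose that $Y(r)\le B_0r$ on an interval $]0,r_1]\subset\,]0,1]$, and that $(1+B_0)^2\theta_\lambda\le1/2$. In this step, $C$ is independent of $B_0$, $M$, $\lambda$ and $r_1$.

We have $|\eta|\le F_\lambda/2$ and $|D\rho|\le C(1+Y)w_\lambda$. Since $Q$ is regular, $r^{2m}\rho^2\phi$ vanishes at the origin. The function $r^{2m}F_\lambda w_\lambda$ is comparable to a non-decreasing one. Integrating the second equation of (2.2), we obtain

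$$|\phi(r)|\le\frac{C\,(1+Y(r))}{r^{2m}F_\lambda(r)^2}\int_0^r\tau^{2m+1}F_\lambda w_\lambda\,d\tau\le C\,(1+Y(r))\,\frac{r^2w_\lambda}{F_\lambda}.\tag{4.5}$$

The first equation of (2.2) reads
$$\mathcal L_\lambda\eta=(\phi^2+2r^2\phi+2\beta r^2)\rho+R,\qquad |R|\le CF_\lambda^{2\sigma-1}\eta^2\le C\frac{\eta^2}{F_\lambda}.$$
From (4.2) and (4.5),
$$\phi^2\rho+|R|\le C(1+B_0)^2\theta_\lambda\,rw_\lambda,\qquad r^2|\phi|\rho\le C(1+Y)\,rw_\lambda,\qquad |\beta|r^2\rho\le CM\,rw_\lambda .$$
Hence $|\mathcal L_\lambda\eta|\le C(1+M+Y)\,rw_\lambda$.

We apply Duhamel's formula in the variable $\log r$, with the second point of Lemma 4.1. There is no contribution from the origin, since $Y(r)\to0$ there. We find
$$Y(r)\le C\int_0^r\big(1+M+Y(\tau)\big)\,d\tau,$$
and so $Y(r)\le C_1(1+M)r$ by Gronwall's lemma.

Choose $B_0=2C_1(1+M)$, and then $\lambda$ small. The assumption $Y(r)\le B_0r$ holds near the origin, and we have improved it by a factor two. By continuity, it holds up to $r=1$. The bounds prevent $Q$ from vanishing or blowing up, and (4.3) follows.

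**Step 2. The limit $\lambda\to0$.** By compactness, it suffices to prove (4.4) along sequences such that $b$ converges and $\zeta_0\lambda^{-i\nu}\to\zeta$. We denote the limit of $b$ by $b$ again. For $r\ge\lambda$, we have $w_\lambda=\lambda^mr^{-m}$. Lemma 4.1 gives
$$\lambda^{-m}(F_\lambda-1)\to\operatorname{Re}(\zeta r^{\gamma_+})\quad\text{in }C^1_{\rm loc}(]0,1]).$$
By (4.3), $\lambda^{-m}Z$ is bounded on compact subsets of $]0,1]$, and by (2.2), so is its derivative. Every limit point solves (2.3), and (4.3) shows that it satisfies the estimate of Lemma 3.1. It is therefore given by (3.2), which proves (4.4). □

## 5. EXISTENCE OF THE PROFILES

*Proof of Theorem 1.1.* By Proposition 3.3, the kernel of $\mathcal M$ is spanned by a vector $(\zeta_*,d_*,b_*)$ with $|\zeta_*|=|\zeta_0|$ and $b_*\ne0$. Write $\zeta_*=\zeta_0e^{i\nu\alpha_*}$ with $\alpha_*\in\mathbb R$. The map
$$\Phi:\mathbb R^3\to\mathbb R^3,\qquad\Phi(\alpha,d,b)=\mathcal M(\zeta_0e^{i\nu\alpha},d,b),$$
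vanishes at $(\alpha_*,d_*,b_*)$. Its differential there is
$$(\dot\alpha,\dot d,\dot b)\mapsto\mathcal M(i\nu\zeta_*\dot\alpha,\dot d,\dot b).$$
This map is injective, because a real multiple of $i\zeta_*$ can equal a real multiple of $\zeta_*$ only if both vanish. So there is a closed ball $\mathcal B$ centered at $(\alpha_*,d_*,b_*)$, of radius less than $\pi/(2\nu)$, in which $\Phi$ has no other zero and has Brouwer degree $\pm1$.

For $j\in\mathbb N$ and $(\alpha,d,b)\in\mathcal B$, set

$$\lambda=e^{-\alpha-j\pi/\nu},\qquad \beta=(-1)^jb\lambda^m,\qquad c=1+(-1)^jd\lambda^m,\tag{5.1}$$

and
$$\Phi_j(\alpha,d,b)=(-1)^j\lambda^{-m}\big(Z^{\rm in}(\lambda,\beta)-Z^{\rm out}(c,\beta)\big).$$
For large $j$, this map is well defined and continuous on $\mathcal B$. We have $\zeta_0\lambda^{-i\nu}=(-1)^j\zeta_0e^{i\nu\alpha}$. Propositions 2.2 and 4.2 therefore show that $\Phi_j\to\Phi$ uniformly on $\mathcal B$.

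For large $j$, the map $\Phi_j$ thus has degree $\pm1$, and has a zero in $\mathcal B$. These zeros converge to $(\alpha_*,d_*,b_*)$. Let $\lambda_j$, $\beta_j$, $c_j$ be the corresponding values in (5.1).

For these parameters, the regular solution and the outgoing state have the same $Z(1)$. After multiplying the former by a constant of modulus one, they form a single solution $Q_j$ of (1.3) on $\mathbb R^n$. It does not vanish, so it is smooth by elliptic regularity. For large $r$,
$$Q_j=c_*r^{-a-i\beta_j}g(r^2),\qquad g(z)=c_j+O(1/|z|),$$
with $g$ holomorphic in a half-plane. Cauchy's estimates give (1.4), with the constant $c_*c_j>0$.

Since $|Q_j(0)|=c_*\lambda_j^{-a}$, the second point holds with $A=c_*e^{a\alpha_*}$ and $B=b_*e^{-m\alpha_*}$.

Finally, $|Q_j|/W_j=\rho/F_{\lambda_j}$. On $]0,1]$, this is $1+O(\theta_{\lambda_j})$ by (4.3). On $[1,\infty[$, both $\rho$ and $F_{\lambda_j}$ tend uniformly to $1$. □

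*Proof of Corollary 1.3.* Set $\kappa=1-i\mu$. The profile equation for (1.7) is (1.3) with $\Delta$ replaced by $\kappa\Delta$. With the same changes of unknown as before, (2.4) becomes
$$g''+\Big(\frac i\kappa+\frac{s-i\beta}z\Big)g'=\frac1{4z^2}\Big(\beta^2+2im\beta+\Lambda-\frac\Lambda\kappa|g|^{2\sigma}\Big)g.$$
In (2.5), $e^{-\tau}$ is replaced by $e^{-\tau/\kappa}$. For small $\mu$, the same contraction yields outgoing states that depend continuously on $(c,\beta,\mu)$. The regular solution on $[0,1]$ is continuous in $(\lambda,\beta,\mu)$ as well.

Fix $J$ large values of $j$. For each of them, the matching map is a uniformly small perturbation of $\Phi_j$ on $\mathcal B$ when $\mu$ is small. It still has degree $\pm1$, hence a zero, which gives a solution satisfying (1.4) as above. The ranges of $\lambda$ in (5.1) are disjoint for different $j$, so the values of $|Q(0)|$ are distinct. □

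## 6. BLOW-UP WITH FINITE ENERGY

We now prove Theorem 1.2. We solve the equation backwards from the singular time, as in [Mer90] and [BW97]. Since $G(u)=|u|^{2\sigma}u$ need not be smooth at zero, we work with solutions that never vanish, following an idea of [CN17]. Write
$$\mathcal E(v)=i\partial_tv+\frac12\Delta v+G(v).$$

Fix an integer $N>n/2+1$ with $2\sigma N\ge1$, and an integer $k\ge\max(\ell+1,2N+2n)$. Let
$$u^*=c|x|^{-a-i\beta}\Theta(x),$$
where $\Theta$ is smooth, radial and positive, equal to $1$ for $|x|\le2$, and to $|x|^{a-N}$ for $|x|\ge3$. Since $s>1$, we have $u^*\in\Sigma$.

For $-1\le t<0$, set $\delta=|t|^{1/2}$ and
$$\|f\|_t=\sum_{j+|\alpha|\le k}\big\|\langle x\rangle^j(\delta\partial)^\alpha f\big\|_{L^2}.$$

**Lemma 6.1** (Approximate solution). *For every integer $M\ge k$, there exist $T_M\in\,]0,1]$ and a smooth radial function $v$ on $[-T_M,0[\times\mathbb R^n$ such that:*

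- *$v=U$ for $|x|\le1$, and $v/u^*\to1$ in $W^{k,\infty}(|x|>1)$ as $t\uparrow0$.*
- *$\|\mathcal E(v)(t)\|_t\le C_M|t|^M$.*
- *With $C$ independent of $M$, for $|\alpha|\le k$,*
$$C^{-1}\langle x\rangle^{-N}\le|v|\le C\delta^{-a},\qquad|(\delta\partial)^\alpha v|\le C|v|.\tag{6.1}$$

*Proof.* By (1.4), $|U|$ is comparable to $(L+|x|)^{-a}$, and
$$|\partial^\alpha U|\le C_\alpha(L+|x|)^{-|\alpha|}|U|.$$
On any compact annulus, $U$ is thus bounded away from zero and all its space derivatives are bounded. By (1.1), so are its mixed derivatives. Hence $U$ extends smoothly to $t=0$ away from the origin, with $U(0,x)=c|x|^{-a-i\beta}$.

Let $S^{-j}$ be the space of smooth functions on $\{|x|\ge1\}$ such that $|\partial^\alpha f|\le C_\alpha|x|^{-j-|\alpha|}$ for all $\alpha$. Both $X=\nabla u^*/u^*$ and $|u^*|^{2\sigma}$ belong to $S^{-1}$. For $v_1=u^*e^\chi$, we have

$$\frac{\mathcal E(v_1)}{v_1}=i\partial_t\chi+\frac12\operatorname{div}(X+\nabla\chi)+\frac12(X+\nabla\chi)\cdot(X+\nabla\chi)+|u^*|^{2\sigma}e^{2\sigma\operatorname{Re}\chi}.\tag{6.2}$$

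Take $\chi=\sum_{j=1}^Mt^j\chi_j(x)$. Cancelling the coefficient of $t^j$ in (6.2), for $0\le j<M$, determines $\chi_{j+1}$ from $\chi_1,\dots,\chi_j$. By induction, $\chi_j\in S^{-j}$. The $M$-th time derivative of (6.2) is then bounded in $S^{-M}$, and Taylor's formula gives
$$|\partial^\alpha\mathcal E(v_1)|\le C_{M,\alpha}|t|^M|x|^{-N-M}.$$

On $\{1\le|x|\le2\}$, the function $\log(U/u^*)$ vanishes at $t=0$ and makes (6.2) vanish. Its first $M$ Taylor coefficients in $t$ are therefore the $\chi_j$. On that annulus, $U-v_1=O(|t|^{M+1})$ and $\partial_t(U-v_1)=O(|t|^M)$, together with all space derivatives.

Set $v=\psi U+(1-\psi)v_1$, where $\psi$ is a radial cut-off equal to $1$ near $\{|x|\le1\}$ and supported in $\{|x|<2\}$. The first two points follow, since $M\ge k$ and $N>n/2$. For $|x|\le1$, (6.1) follows from the estimates on $U$. For $|x|\ge1$, it follows from the first point if $T_M$ is small enough. □

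**Lemma 6.2.** *There exist $c_0,C>0$, independent of $M$, such that if $\|\varepsilon\|_t\le c_0\delta^{n/2}$, then $|\varepsilon|\le|v(t)|/2$ and*
$$\|G(v+\varepsilon)-G(v)\|_t\le\frac C{|t|}\|\varepsilon\|_t .$$

*Proof.* Set $\xi=\varepsilon/v$. From (6.1), for $|\alpha|\le k$,

$$|v|\,|(\delta\partial)^\alpha\xi|\le C\sum_{\alpha'\le\alpha}|(\delta\partial)^{\alpha'}\varepsilon|,\qquad |(\delta\partial)^\alpha G(v)|\le C\delta^{-2}|v|.\tag{6.3}$$

Let $|\alpha|\le k/2$. Since $N+k/2+n\le k$, the lower bound in (6.1) and the rescaled Sobolev inequality give
$$\|(\delta\partial)^\alpha\xi\|_{L^\infty}\le C\delta^{-n/2}\|\varepsilon\|_t\le\frac12,$$
if $c_0$ is small.

Now $G(v+\varepsilon)-G(v)=G(v)\big(G(1+\xi)-1\big)$, and $G$ is smooth on the disc of center $1$ and radius $1/2$. In each term of the chain rule of order at most $k$, at most one factor carries more than $k/2$ derivatives of $\xi$. With (6.3), this yields the pointwise bound
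$$\big|(\delta\partial)^\alpha\big(G(v+\varepsilon)-G(v)\big)\big|\le C\delta^{-2}\sum_{\alpha'\le\alpha}|(\delta\partial)^{\alpha'}\varepsilon|,\qquad|\alpha|\le k.$$
We multiply by $\langle x\rangle^j$, $j\le k-|\alpha|$, and take $L^2$ norms. □

*Proof of Theorem 1.2.* We look for $u=v+\varepsilon$, where $\varepsilon$ is a fixed point of
$$\Psi(\varepsilon)(t)=-i\int_t^0e^{i(t-t')\Delta/2}\big(G(v+\varepsilon)-G(v)+\mathcal E(v)\big)(t')\,dt'.$$
Consider the set
$$\mathcal X=\big\{\varepsilon\in C([-T,0[\,;L^2)\ \text{radial}\ ;\ \|\varepsilon(t)\|_t\le|t|^M\ \text{ for all }t\big\}.$$
Following [Kat87], we equip it with the weaker distance $\sup_t|t|^{-M}\|\varepsilon_1(t)-\varepsilon_2(t)\|_{L^2}$. It is complete, by weak lower semicontinuity of the norms $\|\cdot\|_t$. For small $T$, Lemma 6.2 applies to its elements.

The commutation relation $xe^{i\tau\Delta/2}=e^{i\tau\Delta/2}(x-i\tau\nabla)$ gives, for $t\le t'<0$,
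$$\|e^{i(t-t')\Delta/2}f\|_t\le C\|f\|_t\le C\Big(\frac t{t'}\Big)^{k/2}\|f\|_{t'}.$$
Lemmas 6.1 and 6.2 then imply
$$\|\Psi(\varepsilon)(t)\|_t\le\int_t^0\Big(\frac t{t'}\Big)^{k/2}\big(C|t'|^{M-1}+C_M|t'|^M\big)\,dt'\le\Big(\frac C{M-k/2}+C_MT\Big)|t|^M,$$
with $C$ independent of $M$. Also, since $|\varepsilon_1|,|\varepsilon_2|\le|v|/2$, we have
$$|G(v+\varepsilon_1)-G(v+\varepsilon_2)|\le C|t|^{-1}|\varepsilon_1-\varepsilon_2|.$$
So $\Psi$ is Lipschitz with constant $C/M$. We choose $M\ge2k$ large, and then $T$ small. Then $\Psi$ is a contraction on $\mathcal X$.

By interpolation, the fixed point is continuous with values in $H^\ell\cap\Sigma$, and its norm in that space is $O(|t|^{M-\ell/2})=O(|t|^\ell)$. Thus $u=v+\varepsilon$ solves (1.1) and satisfies the first point of the theorem.

On $\{|x|\le1\}$, we have $|U|+|\nabla U|\le C|x|^{-a-1}$, which is square integrable because $s>1$. Dominated convergence, the smoothness of $U$ away from the origin, and Lemma 6.1 give the second point.

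Finally, $|u|\le\frac32|v|\le C|x|^{-a}$. The $L^\infty$ and $L^{n\sigma}$ norms of $u-U$ on the unit ball, and those of $u$ outside it, stay bounded. The last point follows from
$$\|U(t)\|_{L^\infty}=L^{-a}\|Q\|_{L^\infty},\qquad\int_{|x|<1}|U|^{n\sigma}dx=\int_{|y|<1/L}|Q|^{n\sigma}dy\sim c^{n\sigma}|\mathbb S^{n-1}|\log\frac1L .$$
□
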